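# The spectral order of a contact 3-manifold takes every value

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $k\ge1$ we construct infinitely many planar contact rational homology spheres with vanishing Ozsváth–Szabó class and spectral order exactly $k$. This proves, in a stronger form, a conjecture of Kutluhan, Matić, Van Horn-Morris and Wand.

## 1. Introduction

The spectral order $\mathbf o(Y,\xi)\in\mathbb Z_{\ge0}\cup\{\infty\}$ of Kutluhan, Matić, Van Horn-Morris and Wand refines the Heegaard Floer contact class $\hat c(\xi)$. The following was known.

- The order is $0$ for overtwisted structures and $\infty$ for Stein fillable ones. It does not decrease from the concave to the convex end of a Stein cobordism, and it can be finite when $\hat c\neq0$ [KMVW1].
- A codimension-zero submanifold with convex boundary bounds the order from above, and Giroux torsion forces $\mathbf o\le2$. This is due to Juhász and Kang [JK], with a computation corrected by Orbegozo Rodriguez [O].
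- If $\hat c(\xi)=0$ and $c_1(\xi)$ is torsion, then $\mathbf o<\infty$ [KMVW2].

Lower bounds are harder, because $\mathbf o$ is a minimum over Heegaard diagrams with arbitrarily many curves. The introduction of [KMVW1] announces work in progress on showing $\mathbf o>0$, and states the following.

**Conjecture** [KMVW1]. *Infinitely many distinct positive integers occur as spectral orders of contact 3-manifolds with vanishing Ozsváth–Szabó class.*

To my knowledge, no example with $0<\mathbf o<\infty$ has been established in the literature. Algebraic torsion in symplectic field theory does take every value [LW], but no comparison between the two invariants is known.

Fix $k\ge1$. Let $S$ be a sphere with $4k+1$ holes, with oriented boundary circles $c_0,\dots,c_{4k}$. Let $\eta$ be a simple closed curve separating $c_0,\dots,c_k$ from the others. Put

- $N_0=N_1=2$ if $k=1$;
- $N_0=1$ if $k\ge2$;
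- $N_i=4$ in all other cases.

For $m\ge3$, let $(Y_{k,m},\xi_{k,m})$ be supported by the open book with page $S$ and monodromy
$$\phi=\tau_\eta^{-m}\prod_{i=0}^{4k}\tau_{c_i}^{N_i},$$
where $\tau$ denotes a right-handed Dehn twist.

**Theorem.** *For all $k\ge1$ and $m\ge3$,*
$$\hat c(\xi_{k,m})=0\qquad\text{and}\qquad \mathbf o(Y_{k,m},\xi_{k,m})=k.$$
*For fixed $k$, the $Y_{k,m}$ are pairwise non-homeomorphic rational homology spheres.*

So the conjecture holds, and $\mathbf o$ takes every value in $\mathbb Z_{\ge0}\cup\{\infty\}$. The properties listed above also give:

**Corollary.** *Each $\xi_{k,m}$ is tight. If $k'<k$, there is no Stein cobordism with concave end $(Y_{k,m},\xi_{k,m})$ and convex end $(Y_{k',m'},\xi_{k',m'})$.*

This answers affirmatively the question of Latschev and Wendl [LW, Question 1] whether a Heegaard Floer invariant can obstruct Stein cobordisms between contact manifolds whose contact classes vanish.

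**Method.** The upper bound (§3) uses the key idea of [JK]: a computation in a partial open book bounds the order of any open book containing it. We combine this with Baldwin's capping-off triangle map [B].

For the lower bound (§§4–6) we construct, for every arc collection, a cocycle modulo $t^k$ that takes the value $1$ on the contact generator. It counts curves in a version of the open-closed cobordism of Colin, Ghiggini and Honda [CGH]. The obstruction to being a cocycle is a surface of small complexity bounded by periodic orbits. We exclude such surfaces topologically, in the spirit of [LW].

## 2. Conventions and quoted results

Coefficients are in $\mathbb F=\mathbb Z/2$. An *arc collection* $\mathbf a$ is a set of $n$ disjoint properly embedded arcs $a_i\subset S$ containing a basis. Let $b_i$ be the standard push-off of $a_i$, with endpoints moved in the direction of $\partial S$.

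Let $\Sigma=S\cup\bar S$ be the double of $S$, oriented like $S$. The curve $\alpha_i$ is the double of $a_i$. The curve $\beta_i$ equals $\phi(b_i)$ in $S$ and $b_i$ in $\bar S$. In $\bar S$ these two curves meet at one point $x_i$ and cobound two *thin strips*. Each component of $\bar S\setminus\boldsymbol\alpha$ has one basepoint, outside the thin strips. Domains always have multiplicity zero at the basepoints.

Let $C(\mathbf a)$ be the hat Floer complex of this diagram. Its differential counts embedded index-one holomorphic curves in $\mathbb R_s\times[0,1]_\theta\times\Sigma$, with boundary on $\boldsymbol\alpha$ at $\theta=1$ and on $\boldsymbol\beta$ at $\theta=0$ [L]. We put the input at $s=+\infty$. The cycle $\mathbf x=\{x_i\}$ represents the contact class [HKM].

Two opposite quadrants at $x_i$ lie in regions with basepoints. Hence, for a domain from $\mathbf y$ to $\mathbf y'$,
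$$\text{the multiplicities of the two thin strips at }x_i\text{ sum to }[x_i\in\mathbf y']-[x_i\in\mathbf y].\tag{1}$$

Let $|\mathbf y|$ be the number of cycles of the permutation defined by $\mathbf y$. For a curve $v$ counted by the differential, with domain $D$ from $\mathbf y$ to $\mathbf y'$, set
$$J_+=\mu(D)-2e(D)+|\mathbf y|-|\mathbf y'|=n-\chi(v)+|\mathbf y|-|\mathbf y'|.\tag{2}$$
Here $e$ is the Euler measure, $\mu=e+n_{\mathbf y}+n_{\mathbf y'}$, and $\chi(v)$ is the Euler characteristic of the source. The number $J_+$ is even and nonnegative. Weighting curves by $t^{J_+/2}$ gives a differential $\partial_t$ on $C(\mathbf a)[t]$.

Define $o(S,\phi,\mathbf a)$ as the least $j\ge0$ for which some $c\in C(\mathbf a)[t]$ satisfies
$$\partial_tc\equiv t^j\mathbf x\pmod{t^{j+1}},\tag{3}$$
and as $\infty$ if there is none. This is the usual definition: expanding $c=\sum t^{j-i}c_i$ gives the equations of [JK, §2]. We use two results of [KMVW1, Theorem 1.1 and §§3–4].

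**(F1)** The number $o(S,\phi,\mathbf a)$ does not depend on the generic almost complex structure, or on the representative of $\phi$ used to form an admissible diagram.

**(F2)** For any one supporting open book, $\mathbf o(Y,\xi)=\min_{\mathbf a}o(S,\phi,\mathbf a)$.

From now on $(S,\phi)$ is the open book of the Theorem and $Y=Y_{k,m}$. The twists are supported in collars $A_i$ of the $c_i$ and an annulus $A_\eta$ around $\eta$. The rest of $S$ has two components: $Q$, adjacent to $A_0,\dots,A_k$, and $Q'$. Orient $\eta$ so that $\eta=c_0+\dots+c_k$ in $H_1(S)$.

## 3. The upper bound

### 3.1. Localization

For $0\le i\le k$ choose disjoint arcs $a_i$ from $c_i$ to $c_{k+1+i}$, each crossing $A_\eta$ once. Take them radial in the annuli and equally spaced in $A_\eta$. None of them meets $c_{4k}$. Extend $\mathbf a'=\{a_0,\dots,a_k\}$ to a basis $\mathbf a$.

Let $C'$ be the complex of the diagram with the same surface and basepoint, but only the curves coming from $\mathbf a'$. After removing a disc around the basepoint, this is a sutured Floer complex [J]. The following is the gluing map of [JK, §3] in our setting.

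**Lemma 1.** *Adjoining the points $x_j$, for $a_j\notin\mathbf a'$, defines a chain map $(C'[t],\partial_t)\to(C(\mathbf a)[t],\partial_t)$.*

*Proof.* By (1), a holomorphic curve whose input contains $x_j$ has multiplicity zero around $x_j$. So it contains the trivial strip at $x_j$. Deleting these strips leaves a curve for the smaller diagram.

Conversely, in the smaller diagram $x_j$ lies in the region of the basepoint, so adding these strips preserves embeddedness. Trivial strips change neither the index nor $J_+$. ∎

We also write $\mathbf x$ for $\{x_0,\dots,x_k\}\in C'$.

### 3.2. Generators

Choose the representative of $\phi$ so that $\beta_i\cap S$ runs as follows.

1. It leaves $c_i$ just to the right of $\alpha_i$ and turns right in $A_i$ through slightly less than $N_i$ full turns.
2. It crosses $Q$ along the left side of $\alpha_i$.
3. It turns left in $A_\eta$ through slightly less than $m$ full turns.
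4. It crosses $Q'$ along the right side of $\alpha_i$.
5. It turns right in $A_{k+1+i}$ through slightly less than four full turns.

The points of $\beta_i\cap\boldsymbol\alpha$ are then:

- $p_i^0=x_i$, and points $p_i^j\in A_i$ reached after $j$ turns, for $0<j<N_i$;
- points $v_i^j\in A_\eta$ reached after $j/(k+1)$ turns, for $0<j<m(k+1)$;
- three points in $A_{k+1+i}$.

The group $H_1(S)$ is free on $c_0,\dots,c_{4k-1}$. The folding map $\Sigma\to S$ sends $[\alpha_i]$ to $0$ and $[\beta_i]$ to
$$N_ic_i-m\eta-4c_{k+1+i}.\tag{4}$$
These classes are independent, so the diagram has no nonzero periodic domains.

**Lemma 2.** *Apart from $\mathbf x$, only the following generators of $C'$ can be joined to $\mathbf x$ by a domain:*

- *for $k\ge2$, the generator $\mathbf y=\{v_0^{k+1},p_1^1,\dots,p_k^1\}$;*
- *for $k=1$, the generators $\mathbf w_j=\{v_0^j,v_1^{4-j}\}$, $j=1,2,3$.*

*Proof.* Join $\mathbf x$ to a given generator along the $\beta$-curves and return along the $\alpha$-curves, always passing through $c_0,\dots,c_k$. If a domain exists, the image of this cycle in $H_1(S)$ is an integral combination of the classes (4).

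A point in $A_{k+1+i}$ gives $c_{k+1+i}$ the coefficient $-1$, $-2$ or $-3$, which is not divisible by $4$. So no such point occurs, and the image of the cycle must be zero.

Let $I$ be the set of $i$ for which the point on $\beta_i$ lies in $A_\eta$, and let $d$ be the total number of turns of these points. Write $p_i^{j_i}$ for the other points. Then
$$\sum_{i\in I}N_ic_i+\sum_{i\notin I}j_ic_i-d\eta=0.$$
So $N_i=d$ for $i\in I$, and $j_i=d<N_i$ for $i\notin I$. If $I=\emptyset$, then $d=0$ and the generator is $\mathbf x$. Otherwise $d=\min_{i\le k}N_i=N_0$ and $I=\{i\le k:N_i=N_0\}$. This gives the list. ∎

### 3.3. Vanishing

**Lemma 3.** *The cycle $\mathbf x$ is a boundary in $C'$.*

*Proof.* Following [B], we cap off $c_1,\dots,c_k$. Put $\gamma_i=c_i$ for $1\le i\le k$. Let $\gamma_0$ be a further small push-off of $\beta_0$ that meets it twice, once near $x_0$.

For each $i$, the curves $\alpha_i,\gamma_i,\beta_i$ bound a triangle in a thin strip, with a corner at $x_i$. Let $\Delta$ be the union of these triangles. Its other corners form generators $\mathbf x'\in CF(\boldsymbol\alpha,\boldsymbol\gamma)$ and $\Theta\in CF(\boldsymbol\gamma,\boldsymbol\beta)$.

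By (4), every periodic domain of the triple diagram is a multiple of $P$, the difference of the two thin bigons between $\beta_0$ and $\gamma_0$. So the triple diagram is admissible. The complex $CF(\boldsymbol\gamma,\boldsymbol\beta)$ has two generators and the two bigons cancel, so $\Theta$ is a cycle. The generator $\mathbf x'$ is a cycle for the same reason as $\mathbf x$.

*The cycle $\mathbf x'$ is a boundary.* For $i\ge1$, the curve $\gamma_i$ meets $\boldsymbol\alpha$ only once, on $\alpha_i$. So the generators of $CF(\boldsymbol\alpha,\boldsymbol\gamma)$ correspond to the points of $\alpha_0\cap\gamma_0$. Let $q$ be their number.

As in Lemma 2, the complex splits according to classes in $H_1(S)/\langle c_1,\dots,c_k,[\beta_0]\rangle$. The generators have the classes
$$jc_0\quad(0\le j<N_0),\qquad (N_0-j)c_0\quad(0<j<m),$$
and three further distinct classes. Since $m>N_0$, exactly $N_0$ summands have two generators, including the summand of $\mathbf x'$. All others have one generator. So the homology has rank at least $q-2N_0$, with equality only if every two-generator summand is acyclic.

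Now surger $\Sigma$ along $\gamma_1,\dots,\gamma_k$. Then $A_0\cup Q\cup A_\eta$ becomes an annulus, in which $\gamma_0$ makes $N_0$ right turns followed by $m$ left turns. An isotopy away from the basepoint removes $2N_0$ intersections with $\alpha_0$. In $\Sigma$ this is a sequence of isotopies and handleslides of $\gamma_0$ over the $\gamma_i$. By invariance of sutured Floer homology [J], the rank is at most $q-2N_0$. Hence $\mathbf x'$ is a boundary.

*The triangle map sends $\mathbf x'$ to $\mathbf x$.* Let $\Psi:CF(\boldsymbol\alpha,\boldsymbol\gamma)\to C'$ count triangles with a corner at $\Theta$, and then project to the summand of generators joined to $\mathbf x$. This is a chain map.

A triangle contributing $\mathbf w$ to $\Psi(\mathbf x')$ has domain $\Delta+D+jP$, where $D$ is the domain from $\mathbf x$ to $\mathbf w$. If $\mathbf w\ne\mathbf x$, then $x_0\notin\mathbf w$ by Lemma 2. By (1), $D$ is then negative on a thin strip at $x_0$. That strip is not covered by the supports of $\Delta$ and $P$, so the class has no holomorphic representative.

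Thus $\mathbf w=\mathbf x$ and $D=0$, and positivity forces $j=0$. The class $\Delta$ has a unique holomorphic representative. So $\mathbf x=\Psi(\mathbf x')$ is a boundary. ∎

**Proposition 4.** *We have $\hat c(\xi_{k,m})=0$ and $\mathbf o(Y,\xi_{k,m})\le k$.*

*Proof.* By Lemma 1 it suffices to show that $t^k\mathbf x$ is a boundary in $C'[t]$.

Suppose $k\ge2$. The domain $D$ from $\mathbf y$ to $\mathbf x$ is an embedded bigon, with corners $v_0^{k+1}$ and $x_0$, from which $k$ holes have been removed. The boundary of the $i$th hole runs once around $c_i$. Along it, $D$ has a convex corner at $x_i$ and a concave corner at $p_i^1$.

Thus $e(D)=\frac12-k$, $\mu(D)=1$ and $|\mathbf y|=|\mathbf x|$, so $J_+(D)=2k$. By Lemmas 2 and 3, the count of curves in this class is odd and $\partial_t\mathbf y=t^k\mathbf x$.

Suppose $k=1$. For $i=0,1$, consider these regions.

- $H_i$ contains the thin strip from $x_i$ to $c_i$. It is a hexagon with successive corners $x_i,p_i^1,v_{1-i}^1,v_{1-i}^2,v_i^1,p_i^1$.
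- $Z$ contains most of $Q$. It is a rectangle with corners $p_0^1,v_0^1,p_1^1,v_1^1$.
- $R_i\subset A_\eta$ is the rectangle with corners $v_i^1,v_i^2,v_{1-i}^3,v_{1-i}^2$.

The domain from $\mathbf w_2$ to $\mathbf x$ is $D=H_0+H_1+2Z$. It has $e=-1$ and $\mu=0$. The domains from $\mathbf w_1$ and $\mathbf w_3$ to $\mathbf x$ are $D+R_0$ and $D+R_1$, with $e=-1$ and $\mu=1$. Since $|\mathbf w_1|=|\mathbf w_3|=1$, both have $J_+=2$.

The rectangles $R_0$ and $R_1$ go from $\mathbf w_1$ and $\mathbf w_3$ to $\mathbf w_2$, with $J_+=0$. Hence
$$\partial_t\mathbf w_1=\mathbf w_2+\epsilon_1t\,\mathbf x,\qquad \partial_t\mathbf w_3=\mathbf w_2+\epsilon_3t\,\mathbf x$$
for some $\epsilon_1,\epsilon_3\in\mathbb F$. Lemma 3 forces $\epsilon_1+\epsilon_3=1$. So $\partial_t(\mathbf w_1+\mathbf w_3)=t\,\mathbf x$. ∎

## 4. Surfaces bounded by positive loops

Write $Y=Y_1\cup(T^2\times I)\cup Y_2$, where the middle piece is the mapping torus of $A_\eta$. The pieces $Y_1$ and $Y_2$ are obtained from $Q\times S^1$ and $Q'\times S^1$ by attaching solid tori with cores homotopic to the $c_i$. Let $f$ and $f'$ be their circle fibres.

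We have $f\simeq c_i^{N_i}$ for $i\le k$, and $f'\simeq c_j^4$ for $j>k$. In $H_1(T^2)$ we have $f'=f-m\eta$. Each of $Y_1,Y_2$ is Seifert fibred over a disc with at least two singular fibres. So the tori $\partial Y_1$ and $\partial Y_2$ are $\pi_1$-injective in $Y$.

Put $X=\sum_{i\le k}1/N_i$ and $X'=3k/4$. The relations above, together with $\sum_ic_i=0$, present $H_1(Y)$. The determinant of this presentation is, up to sign,
$$(mXX'-X-X')\prod_iN_i.$$
Since $1/X+1/X'\le7/3<m$, this number is positive and strictly increasing in $m$. This proves the last sentence of the Theorem.

Call a loop in $Y$ *positive* if it is freely homotopic to one of the following:

- **(a)** $c_i^q$, for some $i$ and some $q>0$;
- **(b)** a loop in $T^2\times I$ of positive degree over the base circle of the open book.

**Proposition 5.** *Let $R$ be a compact connected oriented surface of genus $g$ with $b\ge1$ boundary circles. If a map $R\to Y$ sends every oriented boundary circle to a positive loop, then $g+b-1\ge k$.*

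*Proof.* Suppose $g+b\le k$. Place each boundary circle on a core or in the interior of $T^2\times I$, according to its type. Make the map transverse to the two tori. By $\pi_1$-injectivity, we can change it rel boundary so that no circle in their preimage bounds a disc in $R$. Let $R_1$ and $R_2$ be the preimages of $Y_1$ and $Y_2$.

*Homological relations.* Write the total classes of $\partial R_1$ on $\partial Y_1$ and of $\partial R_2$ on $\partial Y_2$ as
$$\kappa f-d\eta\qquad\text{and}\qquad\kappa'f'+d'\eta.$$
Let $q_i\ge0$ be the total multiplicity of $\partial R$ on the core $c_i$. The group $H_1(Y_1)$ has generators $f,c_0,\dots,c_k$ and relations $f=N_ic_i$, and similarly for $Y_2$. So there are integers $\kappa_i$ with
$$d-q_i=N_i\kappa_i\ \ (i\le k),\qquad d'-q_j=4\kappa_j\ \ (j>k),\qquad \kappa=\sum_{i\le k}\kappa_i,\quad \kappa'=\sum_{j>k}\kappa_j.\tag{5}$$
The total class $\Gamma\in H_1(T^2)$ of the boundary circles of type (b) satisfies
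$$\Gamma=\kappa f-d\eta+\kappa'f'+d'\eta,\qquad \deg\Gamma=\kappa+\kappa'.\tag{6}$$

*Claim: $d'=0$ and $|d|\le3$.* If $R$ is a disc, it misses the tori and $d=d'=0$. Otherwise $k\ge2$, and no piece of $R$ is a disc. Therefore
$$-\chi(R_1),\,-\chi(R_2)\le-\chi(R)\le2k-3.$$
The bases of $Y_1$ and $Y_2$ are now discs with $\ell=k$ and $\ell=3k$ cone points, all of order $4$. Such an orbifold has a cyclic fourfold cover that is a surface $O$, with $-\chi(O)=3\ell-4$.

Pull this cover back to $R_1$ or $R_2$ and project to $O$. Boundary circles of type (a) map to points, and we cap them off. The result is a map of surfaces rel boundary, of degree $\pm d$ or $\pm d'$.

Kneser's inequality says that such a map satisfies $\chi_-(\text{source})\ge|\deg|\,\chi_-(O)$, where $\chi_-$ sums $\max(0,-\chi)$ over components. Capping does not increase $\chi_-$, so
$$-4\chi(R_1)\ge|d|(3k-4),\qquad-4\chi(R_2)\ge|d'|(9k-4).$$
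Since $3k-4>2k-3$ and $9k-4>4(2k-3)$, the claim follows.

*Conclusion.* As $d'=0$, we have $\kappa'=-\sum_{j>k}q_j/4$. Suppose all boundary circles lie on $c_0,\dots,c_k$. Then $\kappa'=0$ and $\Gamma=0$, so $\kappa=d=0$ by (6). Now (5) gives $\sum_{i\le k}q_i/N_i=0$, contradicting $b\ge1$.

So some boundary circle is of type (b) or lies on a core $c_j$ with $j>k$. It follows that $\kappa=\deg\Gamma-\kappa'>0$. Then some $\kappa_i$ with $i\le k$ is positive, and $d\ge1$ by (5). Thus $R$ is not a disc, which settles $k=1$.

For $k\ge2$ we have $1\le d\le3$. Hence $q_i\equiv d\not\equiv0\pmod4$ for $1\le i\le k$. This gives $k$ further boundary circles, so $b\ge k+1$, a contradiction. ∎

## 5. A model for the monodromy

Fix an **arbitrary** arc collection $\mathbf a$, with $n$ arcs. We realize its Heegaard diagram by an area-preserving map of $\Sigma$.

Give each annulus positively oriented coordinates $(\sigma,r)\in\mathbb R/\mathbb Z\times[0,1]$, extended slightly beyond the annulus. The coordinate $r$ increases away from $\partial S$ in $A_i$, and towards $Q'$ in $A_\eta$. Take the $\alpha_i$ radial near $\partial S$.

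Choose a Morse function $G$ and an area form $\omega$ on $\Sigma$ with these properties.

- Near each annulus, $G=r+\text{const}$ and $\omega=d\sigma\wedge dr$.
- Each $x_i$ is a local minimum of $G$, and is the only critical point of $G|_{\alpha_i\cap\bar S}$.
- Each basepoint is a local maximum.
- All local minima in $\bar S$ have the same value.
- Near each local extremum in $\bar S$, $G=\text{const}\pm|w|^2/2$ in a complex Darboux coordinate $w$. Near $x_i$, the curve $\alpha_i$ is the real axis.

To obtain $G$, prescribe it near the annuli, the arcs $\alpha_i\cap\bar S$ and the basepoints. Extend it to a Morse function, and deepen the minima in $\bar S$ to a common level.

Let $\psi_\delta$ be the time-$\delta$ Hamiltonian flow of $G$, with the sign chosen so that it is generated by $\partial_\sigma$ in the annuli. Let $\Sigma_0$ be $\Sigma$ minus small open round discs about the basepoints, and put $\bar S_0=\bar S\cap\Sigma_0$.

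For a map $\Phi$ preserving $\Sigma_0$, let $M=[0,1]\times\Sigma/(1,p)\sim(0,\Phi(p))$, and let $M_0\subset M$ be the part with fibre $\Sigma_0$. *Orbits* are closed orbits of $\partial_\theta$, possibly multiply covered.

**Lemma 6.** *For all small $\delta>0$ there is an area-preserving diffeomorphism $\Phi$ of $\Sigma$, equal to $\psi_\delta$ near $\bar S$, such that:*

1. *With $\boldsymbol\beta=\Phi(\boldsymbol\alpha)$, we obtain an admissible diagram for $(S,\phi,\mathbf a)$.*
2. *All orbits of period at most $n$ are nondegenerate. Those in $\bar S$ lie over critical points of $G$.*
3. *There is a map $M_0\to Y$ sending the orbits over critical points in $\bar S_0$ to contractible loops, and all other orbits of period at most $n$ to positive loops.*
4. *On $\Sigma_0$, $\omega$ has a primitive $\lambda$ such that $\Phi^*\lambda-\lambda$ and all $\lambda|_{\alpha_i}$ are exact.*

*Proof.* Let $T$ be the identity outside the annuli, and $(\sigma,r)\mapsto(\sigma+\rho(r),r)$ on them. Here $\rho$ is monotone and constant near the ends. It runs from $0$ to $N_i$ on $A_i$, and from $0$ to $-m$ on $A_\eta$.

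Consider $T\psi_\delta$. For small $\delta$, its points of period at most $n$ in $\bar S\cup Q\cup Q'$ are the critical points of $G$, and they are nondegenerate. Its orbits of period at most $n$ in $S$ are positive loops in $Y$:

- in $A_i$ the rotation $\rho+\delta$ is positive, so they are of type (a);
- in $Q$ and $Q'$ they are positive powers of $f$ and $f'$, so they are of type (a);
- in $A_\eta$ they are of type (b).

Obtain $\Phi$ by a small Hamiltonian perturbation in the interior of $S$, making these orbits nondegenerate and $\Phi(\boldsymbol\alpha)$ transverse to $\boldsymbol\alpha$. By compactness, each new orbit of period at most $n$ is close to an old one, so those in $S$ are still positive.

In $\bar S$, the arcs of $\Phi(\boldsymbol\alpha)$ are the standard push-offs. In $S$, they are isotopic rel endpoints to the $\phi(b_i)$. This gives (2), and (1) apart from admissibility.

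For (3), the part of $M_0$ with fibre $S$ is the complement of a neighbourhood of the binding in $Y$. The flow $\psi$ identifies the rest with $S^1\times\bar S_0$, and the circles $S^1\times\{p\}$ for $p\in\partial S$ are meridians of the binding. The surface $\bar S_0$ retracts onto the union of $\partial S$ and the arcs $\alpha_i\cap\bar S$. Meridians are contractible in $Y$, so the inclusion extends over each $S^1\times(\alpha_i\cap\bar S)$, and hence over $M_0$. It sends every circle $S^1\times\{p\}$ to a contractible loop.

For (4), recall that $b_1(Y)=0$. So the real periodic domains are spanned by the differences $E-\Phi(E)$, where $E$ is a component of $\Sigma\setminus\boldsymbol\alpha$. These have area zero, which proves admissibility.

It also shows that the periods of a primitive of $\omega$ on the $\alpha_i$ and $\beta_i$ satisfy every linear relation among these curves in $H_1(\Sigma_0;\mathbb R)$. Subtracting a closed form gives $\lambda$ with all these periods zero. Then $\Phi^*\lambda-\lambda$ has zero periods on the $\alpha_i$ and on the invariant circles $c_j$. These curves generate $H_1(\Sigma_0)$. ∎

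## 6. The lower bound

**Proposition 7.** *For the diagram of Lemma 6, with $\delta$ small, there is an $\mathbb F[t]$-linear map*
$$\varepsilon:C(\mathbf a)[t]\to\mathbb F[t]/(t^k)$$
*with $\varepsilon\circ\partial_t=0$ and $\varepsilon(\mathbf x)=1$.*

We use the following standard analytic tools: SFT compactness [BEHWZ], generic regularity of somewhere injective curves, positivity of intersections, and gluing of regular curves along nondegenerate chords and simple orbits. See [L] for the strip, and [CGH] for fibrations over the base $B$ below. We will not need regularity or gluing for any multiple cover.

We also use the theorem of Salamon and Zehnder [SZ, Theorem 7.3].

**(F3)** Let $G$ be a Morse–Smale function on a closed symplectically aspherical manifold, for the metric of a compatible almost complex structure. For small $\delta$, every Floer cylinder of $\delta G$ of index at most one is a gradient trajectory, and is regular.

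### 6.1. The cobordism

Let $B$ be the cylinder $\mathbb R_s\times(\mathbb R/\mathbb Z)_\theta$ slit along $[0,\infty)\times\{0\}$, with the square-root chart at the tip. It is a disc with one boundary puncture and one interior puncture.

Let $\pi:W\to B$ be the pullback of the flat $\Sigma$-bundle $\mathbb R\times M$. Its positive end is that of $\mathbb R\times[0,1]\times\Sigma$, and its negative end is that of $\mathbb R\times M$. Parallel transport of $\alpha_i$ along $\partial B$ gives disjoint Lagrangians $L_i$. In the positive end, $L_i$ is $\alpha_i$ at $\theta=1$ and $\beta_i$ at $\theta=0$.

Our almost complex structures preserve the fibres and the horizontal planes, and make $\pi$ holomorphic. Each is therefore a family of complex structures on the fibres. We choose them as follows.

Fix a complex structure $\mathfrak j$ on $\Sigma$ for which $G$ is Morse–Smale. Take it standard in the coordinates $w$, and in the coordinate $\sigma+ir$ near $\partial S$. Take $\delta$ small enough for (F3).

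On $\mathbb R\times M$, use an $s$-invariant family equal to $\psi_{\delta\theta}^*\mathfrak j$ near $\bar S$. There the *product coordinates* $(\theta,\psi_{\delta\theta}(p))$ turn holomorphic sections into Floer cylinders of $\delta G$, with the higher critical point at $s=+\infty$.

On the strip, use a generic $s$-invariant family. On $W$, use a generic family matching these choices at the ends. All families are standard on the discs about the basepoints.

We consider only curves that miss the sections given by the basepoints and whose ends lie in $\Sigma_0$. Such a curve cannot enter the removed discs, since the harmonic function $\log|w|$ would have an interior minimum. So these curves and their limits have fibre coordinate in $\Sigma_0$.

By Lemma 6(4), the energy $\int u^*\omega\ge0$ depends only on the asymptotics, and there are no nonconstant bubbles in fibres. The actions of two critical points in $\bar S_0$ differ by $\delta$ times the difference of their $G$-values. In particular, all minima in $\bar S_0$ have the same action.

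### 6.2. Curves, weight and defect

A *curve with input $\mathbf y$* is such a holomorphic map $u:F\to W$, from a possibly disconnected punctured surface, with these properties:

- $\pi\circ u$ is proper of degree $n$, and nonconstant on each component;
- $\partial F$ consists of $n$ arcs, one on each $L_i$;
- the positive ends are the chords of $\mathbf y$;
- the negative ends are orbits over critical points of $G$ in $\bar S_0$.

**Lemma 8.** *For generic choices, all such curves are regular. The horizontal section at $x_i$ has index zero.*

*Proof.* Each component is somewhere injective, and different components have different images, because each $L_i$ is used once.

On a non-horizontal component, choose an injective point over the compact part of $B$ where both the horizontal and vertical derivatives are nonzero. Variations of the fibre complex structure span the normal directions there. So the usual transversality argument applies. It also applies to nontrivial curves in the strip.

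A horizontal component lies over a critical point of $G$ on $\boldsymbol\alpha\cap\bar S$. It is therefore the section at some $x_i$, covered once. For the standard fibre structure, divide normal vector fields by $e^{\delta(s+i\theta-i)}$. This identifies the linearized problem with $\bar\partial$ on a disc, for functions that are real on the boundary and vanish at one boundary point. The index is zero.

For any fibre structure the index is the same. An element of the kernel has zero energy by Stokes' theorem, so it is parallel. As it decays, it vanishes. ∎

Let $u$ have $n$ negative ends, so that each is a simple orbit. Fill in the punctures of $F$, and suppose the components have genera $g_j$ and $b_j$ boundary circles. Define the *weight*
$$\operatorname{wt}(u)=\sum_j(g_j+b_j-1).$$
Each term is nonnegative. Since $L_i$ joins $\alpha_i$ to $\beta_i$, the boundary circles correspond to the cycles of $\mathbf y$. Hence
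$$2\operatorname{wt}(u)=|\mathbf y|-n-\chi(F).$$
By (2), gluing on a strip curve $v$ increases the weight by $J_+(v)/2$.

Now suppose also that at most one negative end is not at a minimum. In product coordinates near a minimum, Floer's equation reads $\partial_sw+i\partial_\theta w=\delta w$. So an end at that minimum has the form
$$w=e^{\delta s}\,h\big(e^{2\pi(s+i\theta)}\big),\tag{7}$$
with $h$ holomorphic near $0$.

Define the *defect* of $u$ as its algebraic number of double points, plus the sum of $\operatorname{ord}_0(h-h')$ over pairs of ends at the same minimum. All terms are nonnegative.

The defect is constant in continuous families. To see this, cut at a very negative height where the ends are disjoint. The count above this height is locally constant. The contribution below it is the sum of the winding numbers of the differences $h-h'$, which is also locally constant.

Let $\mathcal M^I(\mathbf y)$ be the space of curves with input $\mathbf y$ that have $n$ negative ends, all at minima, and have Fredholm index $I$, defect zero and weight less than $k$. The negative punctures are unlabelled. By Lemma 8 this is a manifold of dimension $I$.

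### 6.3. Compactness

**Lemma 9.** *The set $\mathcal M^0(\mathbf y)$ is finite. The space $\mathcal M^1(\mathbf y)$ compactifies to a one-manifold whose boundary consists of the following pairs, of total weight less than $k$:*

- **(A)** *an embedded index-one strip curve from $\mathbf y$ to some $\mathbf y'$, and an element of $\mathcal M^0(\mathbf y')$;*
- **(B)** *a curve with input $\mathbf y$, index zero and defect zero, with one end at a saddle and $n-1$ ends at minima, and a descending gradient trajectory from that saddle to a minimum.*

*Proof.* Let $u_\nu\in\mathcal M^I(\mathbf y)$, with $I\le1$. Energy and topology are bounded, so a subsequence converges to a building. It has strip levels, one level in $W$, and levels in $\mathbb R\times M_0$. All its orbits have period at most $n$.

*Step 1: every orbit of the building lies over $\bar S_0$.* Suppose one does not. For large $\nu$, cut $u_\nu$ at a height in the corresponding neck. Let $K$ be the component below the cut that has this neck in its boundary. Say $K$ has genus $g$ and $b$ boundary circles, and lies in the component $F_j$ of the source.

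Every component of $F_j\setminus K$ contains a piece that maps onto the part of $B$ above the cut. It therefore contains a boundary circle of $F_j$. So there are at most $b_j$ such components, and $g_j\ge g+b-b_j$. Thus
$$g+b-1\le g_j+b_j-1\le\operatorname{wt}(u_\nu)<k.$$
Map $K$ to $Y$ using Lemma 6(3). Cap off its negative ends, and also those boundary circles that approximate orbits over $\bar S_0$. At least one boundary circle remains, and all remaining circles are positive. This contradicts Proposition 5.

*Step 2: the levels in $\mathbb R\times M_0$ lie over $\bar S$.* Let $v$ be a nonconstant component of such a level. Choose a small regular value $r_0>0$ of the collar coordinate along $\partial S$. Let $v_+$ be the part of $v$ on the $S$ side of $r=r_0$. It is compact by Step 1, so $\int_{\partial v_+}d\theta=0$.

In product coordinates, the rest of $v$ projects to the enlarged copy of $\bar S$. This projection has degree zero because it misses the basepoints. The angular product coordinate is $\sigma+\delta\theta$, so $\int_{\partial v_+}d(\sigma+\delta\theta)=0$. Hence $\int_{\partial v_+}d\sigma=0$.

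But $\sigma+ir$ is locally holomorphic on $v$, so $d\sigma>0$ along $\partial v_+$. Therefore $\partial v_+$ is empty, and so is $v_+$.

*Step 3: indices.* Trivialize $T\bar S$. An orbit of period at most $n$ over a critical point of Morse index $i$ has Conley–Zehnder index $i-1$.

Glue the levels in $\mathbb R\times M_0$ topologically, smoothing any nodes. Let $K$ be a resulting component, with genus $g$ and $q\ge1$ negative ends. These ends are simple orbits at minima. Let $i_1,\dots,i_p$ be the Morse indices at its positive ends. By Step 2 the relative Chern number vanishes, so
$$\operatorname{ind}K=-\chi(K)+\sum_{l}(i_l-1)+q=2g+2(q-1)+\sum_li_l\ \ge0.\tag{8}$$

By regularity, the level in $W$ has nonnegative index, and each nontrivial strip level has index at least one. In these levels boundary nodes do not occur, because the $n$ sheets over a boundary point lie on disjoint Lagrangians. Interior nodes and constant components contribute at least two to the total index.

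The total index is at most one. So those levels have no nodes, and (8) gives $g=0$ and $q=1$ for every $K$. Each $K$ thus has degree one and is a chain of Floer cylinders. By (F3), it is either trivial or a single gradient trajectory from a saddle to a minimum.

It follows that there is no breaking when $I=0$. When $I=1$, a broken limit consists of an index-zero curve $u'$ in $W$, together with either one index-one strip curve or one gradient trajectory.

*Step 4: defects.* In the first case, the defect of $u_\nu$ is the defect of $u'$ plus the algebraic number of double points of the strip curve. It vanishes exactly when $u'$ has defect zero and the strip curve is embedded.

In the second case, we claim that $u_\nu$ and $u'$ have the same defect. The $n-1$ ends that do not break stay in the coordinate discs below some fixed height. By the maximum principle, their functions $h$ in (7) are bounded independently of $\nu$.

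The remaining end follows the gradient trajectory and enters a coordinate disc near heights $s_\nu\to-\infty$. Below those heights its function $h$ satisfies $e^{\delta s_\nu}h\to c$ uniformly, for a constant $c\ne0$. So for large $\nu$ it differs from all the other functions $h$, including at $0$. This end adds nothing to the defect, which proves the claim.

*Step 5: gluing.* All components in (A) and (B) are regular, and they are joined along nondegenerate chords or simple orbits. Each pair is therefore the limit of exactly one end of the space of index-one curves. By Step 4, that end has defect zero. ∎

### 6.4. Conclusion

*Proof of Proposition 7.* Define
$$\varepsilon(\mathbf y)=\sum_{u\in\mathcal M^0(\mathbf y)}t^{\operatorname{wt}(u)}.$$
Fix $j<k$, and count the boundary points of the weight-$j$ part of $\mathcal M^1(\mathbf y)$. Those of type (A) give the coefficient of $t^j$ in $\varepsilon(\partial_t\mathbf y)$.

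Those of type (B) come in pairs. Indeed, a saddle in $\bar S_0$ has exactly two descending trajectories. Both stay in $\bar S_0$, since $\nabla G$ points outward along its boundary. Both end at minima, by the Morse–Smale condition, and neither changes the weight. Hence $\varepsilon(\partial_t\mathbf y)=0$.

All minima in $\bar S_0$ have the same action, so a curve in $\mathcal M^0(\mathbf x)$ has zero energy. It is therefore the union of the horizontal sections at the $x_i$. This union has index, weight and defect zero. So $\varepsilon(\mathbf x)=1$. ∎

*Proof of the Theorem.* Suppose (3) holds with $j<k$ in the diagram of Lemma 6. Applying $\varepsilon$ and reducing modulo $t^{j+1}$ gives $0\equiv t^j$, which is false. By (F1), $o(S,\phi,\mathbf a)\ge k$.

The collection $\mathbf a$ was arbitrary, so (F2) gives $\mathbf o(Y_{k,m},\xi_{k,m})\ge k$. Proposition 4 gives the opposite inequality and the vanishing of $\hat c$. The statement about the underlying manifolds was proved at the start of §4. ∎
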